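# Homology stability for moduli spaces of manifolds and arbitrary products of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove integral homology stability, in a linear range, for the moduli spaces of the manifolds $W\,\#\,g(S^p\times S^q)$, for all $2\le p<q$ and every compact simply connected smooth manifold $W$ with non-empty boundary. This was previously known for $q<2p-2$ and sufficiently highly connected $W$. In particular, the stability theorem of Galatius and Randal-Williams has an analogue in every odd dimension $d\geq 5$. We also show that stability fails for $p=1$ in every dimension $d\ge 4$. The proof trades handles for links, which we treat as configurations with non-local data.

## Introduction

The moduli space $\mathcal M(W)=B\mathrm{Diff}_\partial(W)$ of a compact smooth $d$-manifold $W$ classifies bundles with fibre $W$ and trivialised boundary. Suppose that $\partial W\ne\varnothing$, fix $1\le p\le q$ with $p+q=d$, and write $W_g=W\,\#\,g(S^p\times S^q)$. Adding a summand near the boundary and extending diffeomorphisms by the identity defines a stabilisation map
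$$\mathcal M(W_g)\longrightarrow \mathcal M(W_{g+1}).\tag{1}$$

These maps are homology isomorphisms in a range of degrees for surfaces, by Harer [Har], and for $3$-manifolds, by Lam [L]. Galatius and Randal-Williams [GRW] proved the same for $p=q\ge3$ and every simply connected $W$. Konno and Lin [KL] showed that it is false for $p=q=2$.

For $p<q$, and hence in odd dimensions, less is known. Perlmutter [Pe] proved stability when $q<2p-2$, under an additional connectivity hypothesis on $W$. His inequality forces $d\ge9$, and the case of $S^2\times S^3$ is recorded as open in [J]. Grey [Gr] obtained rational results for block diffeomorphisms in a similar range of $p$ and $q$. The difficulty is that $q$-spheres intersect in manifolds of positive dimension, and outside the metastable range there are higher-order obstructions to separating them.

We remove both of Perlmutter's restrictions.

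**Theorem A.** *Let $2\le p<q$, and put $d=p+q$ and $s=\lfloor (d-2)/(p-1)\rfloor$. Let $W$ be a compact simply connected smooth $d$-manifold with non-empty boundary. Then (1) induces a surjection on integral homology in degrees $\le \frac{g-4}{s+2}$ and an isomorphism in degrees $\le\frac{g-4}{s+2}-1$.*

The range does not depend on $W$. Its slope is $1/5$ for $S^2\times S^3$ and $1/4$ for $S^n\times S^{n+1}$ with $n\ge3$. We do not claim that it is optimal: where the theorem of [Pe] applies, it gives slope $1/2$. The hypothesis $p\geq 2$, however, is necessary.

**Theorem B.** *Let $p=1$ and $d\ge4$. There is a compact simply connected $d$-manifold $W$ such that, for every $g\geq 0$, the map on $H_1(-;\mathbb Z)$ induced by (1) has cokernel of infinite rank.*

Together with [GRW] and [KL], this settles the question for all products of two spheres in dimensions $d\ge4$: stability holds for every simply connected $W$ if and only if $p\ge2$ and $d\ge5$.

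Our starting point is an idea of Palmer and Tillmann [PT]. They observed that data attached to a configuration need not be attached to its individual points for stability to hold. It suffices that the homology of the space of data be a coefficient system of finite degree, which one then feeds into a Serre spectral sequence. We prove such a degree bound in a setting where the space of data is not a product (Proposition 2.1). By the multiple disjunction theorem of Goodwillie and Klein [GK], it applies to links of codimension at least three, whose non-local data is the linking between components. This also gives a new stability theorem for moduli spaces of links (Corollary 2.7).

To prove Theorem A, we resolve $\mathcal M(W_g)$ by systems of $p$-spheres alone, which are disjoint by general position. This is analogous to the use of unimodular sequences without chosen complements for general linear groups [vdK]. Surgery turns such a system into an unlink of $(q-1)$-spheres. The degree bound says that, in homological degree $i$, at most $si$ components of this unlink interact at a time. The remaining components split off, and each of them gives back a whole summand $S^p\times S^q$. Thus we never have to separate two $q$-spheres.

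**Outline.** In §1 we set up models for the moduli spaces and their stabilisation maps. In §2 we prove the degree bound and apply it to links. In §3 we construct the resolution by $p$-spheres and prove Theorems A and B.

## 1. Moduli spaces and stabilisation maps

### 1.1. Moduli spaces of manifolds

All manifolds are smooth, and homology has integral coefficients. For a manifold $V$ without boundary, let $G(V)$ be the topological group of compactly supported diffeomorphisms. Extension by the identity makes $BG(V)$ functorial for open embeddings, and $BG(\operatorname{int}W)\simeq\mathcal M(W)$. A *framed embedding* is an embedding with a trivialisation of its normal bundle. We use two standard facts.

* **(M1)** An isotopy of open embeddings $V\to V'$ induces a homotopy of maps $BG(V)\to BG(V')$. Conjugation by an element of $G(V)$ induces a self-map of $BG(V)$ that is canonically homotopic to the identity. These homotopies are compatible with passing to open subsets that are preserved by the isotopy, respectively that contain the support of the element.
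* **(M2)** Let $K\subset V$ be a closed framed submanifold and $\mathcal O$ its $G(V)$-orbit in the space of framed embeddings. By isotopy extension, $\mathcal O$ is a union of path components, and the natural map from $BG(V\smallsetminus K)$ to the homotopy orbit space $\mathcal O/\!\!/G(V)$ is a weak equivalence.

The *total complex* of a cubical diagram of spaces is the iterated mapping cone of its singular chain complexes, with the terminal vertex unshifted. If no vertex of a cube of chain complexes has homology below a given degree, then neither does the iterated cone.

### 1.2. Sites

Let $W$, $p$, $q$ and $s$ be as in Theorem A. Fix an orientation of $W$ and a boundary chart $\mathbb R^{d-1}\times[0,\infty)\subset W$.

**Definition 1.1.** For $a=1,2,\dots$, let $D_a\subset\mathbb R^{d-1}$ be the closed unit disc centred at $(3a,0,\dots,0)$. The $a$th *site* is the closed subset $B_a=D_a\times(0,3]$ of $\operatorname{int}W$. Choose unknotted $(q-1)$-spheres $K_a$ in the interior of $D_a\times[1,2]$, with the standard framing, all translates of one another. We allow each site to be in one of four *states*:

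* $\mathsf B$: the site is left intact;
* $\mathsf O$: the whole site is omitted;
* $\mathsf U$: the unknot $K_a$ is removed;
* $\mathsf P$: surgery is performed on $K_a$.

All but finitely many sites are left intact.

Surgery on $K_a$ forms the connected sum with $S^p\times S^q$, and its belt sphere is $x_a=S^p\times\{*\}$. The complement of $x_a$ after the surgery is the complement of $K_a$ before it. We therefore have open inclusions
$$\mathsf O\subset\mathsf U\subset\mathsf B\qquad\text{and}\qquad \mathsf U\subset\mathsf P,$$
and inclusions at different sites commute. All of these manifolds are simply connected, since $K_a$ has codimension $p+1\ge3$.

**Notation 1.2.** If a word $w$ records the states of finitely many sites, the others being intact, we write $\langle w\rangle$ for the singular chain complex of $BG(V)$, where $V$ is the resulting manifold. We also allow a site to carry the cone of an inclusion of states, in which case $\langle w\rangle$ is the total complex of the resulting cube. Two such cones have names:
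$$\mathsf L=\operatorname{cone}(\mathsf O\to\mathsf U),\qquad \mathsf R=\operatorname{cone}(\mathsf O\to\mathsf P).$$
Exponents denote repeated letters. Subscripts indicate sites when this is needed.

**Lemma 1.3.** *The following hold naturally in $w$.*

1. *The map $\langle\mathsf Ow\rangle\to\langle\mathsf Bw\rangle$ is a quasi-isomorphism.*
2. *There is a splitting $H_*\langle\mathsf Uw\rangle\cong H_*\langle\mathsf Ow\rangle\oplus H_*\langle\mathsf Lw\rangle$.*
3. *The cone of $\langle\mathsf Uw\rangle\to\langle\mathsf Bw\rangle$ has the homology of $\langle\mathsf Lw\rangle$, shifted up by one.*

*Proof.* Pushing upwards in the last coordinate near a site shows that $\mathsf O\subset\mathsf B$ is an isotopy equivalence, by isotopies that fix all other sites. So (1) follows from (M1). Parts (2) and (3) follow since this map factors through $\langle\mathsf Uw\rangle$. The second summand in (2) is the kernel of $H_*\langle\mathsf Uw\rangle\to H_*\langle\mathsf Bw\rangle$. ∎

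We may thus insert or delete letters $\mathsf O$ freely. The inclusion $\mathsf P^g\mathsf O\subset\mathsf P^{g}\mathsf P$ is a model for (1), so
$$H_*\langle\mathsf P^g\mathsf R\rangle\cong H_*(\mathcal M(W_{g+1}),\mathcal M(W_g)).\tag{2}$$

The next lemma is a version of a standard step in relative stability arguments; compare [RWW].

**Lemma 1.4.** *The map $H_*\langle\mathsf O\mathsf O\mathsf Rw\rangle\to H_*\langle\mathsf P\mathsf P\mathsf Rw\rangle$ is zero.*

*Proof.* Given two sites $a$ and $b$, choose a compactly supported isotopy $f_r$ of $\mathbb R^{d-1}$, supported away from the other discs, such that $f_0=\mathrm{id}$ and $f_1$ exchanges $D_a$ and $D_b$ by translations. Put $\tau(u,y)=(f_{\rho(y)}(u),y)$, where $\rho=1$ on $[0,4]$ and $\rho=0$ on $[5,\infty)$. This diffeomorphism exchanges the two sites together with their states.

If both states are $\mathsf P$, or both are $\mathsf B$, we may deform $\rho$ on $[0,1]$ until it vanishes near $0$. This is an isotopy from $\tau$ to a compactly supported diffeomorphism, and it is supported away from the other sites. By (M1) and Lemma 1.3(1), $\tau$ acts as the identity on $H_*\langle\mathsf P\mathsf Pw'\rangle$ and on $H_*\langle\mathsf O\mathsf Ow'\rangle$, for any word $w'$. Hence, on homology:

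* the maps $\mathsf{OO}\to\mathsf{PO}$ and $\mathsf{OO}\to\mathsf{OP}$ have the same kernel;
* the maps $\mathsf{PO}\to\mathsf{PP}$ and $\mathsf{OP}\to\mathsf{PP}$ have the same image.

Now suppress $w$, and let $z\in H_i\langle\mathsf{OOR}\rangle$. Its boundary in $H_{i-1}\langle\mathsf{OOO}\rangle$ dies in $\langle\mathsf{OOP}\rangle$, and hence also in $\langle\mathsf{POO}\rangle$. So the image of $z$ in $H_i\langle\mathsf{POR}\rangle$ lifts to $H_i\langle\mathsf{POP}\rangle$. The image of this lift in $H_i\langle\mathsf{PPP}\rangle$ comes from $H_i\langle\mathsf{PPO}\rangle$, so it vanishes in $H_i\langle\mathsf{PPR}\rangle$. ∎

## 2. Links as configurations with non-local data

In this section we bound the number of components of a link that can take part in a homology class of a given degree. The bound is an instance of the following general statement.

Let $I$ be a finite set. Let $E$ be a contravariant functor from subsets of $I$ to based path-connected spaces, with $E(\varnothing)=*$. We think of $E(S)$ as a space of configurations indexed by $S$, and of the structure maps as forgetful maps. For non-empty $T\subseteq I$, write $E|_T$ for the cube of subsets of $T$, and $F(T)$ for its total homotopy fibre at the basepoint.

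**Proposition 2.1.** *Let $\ell\ge1$ be an integer, and suppose that*

* *for each $a\in I$ there are based maps $E(S)\to E(S\cup\{a\})$, natural in $S\subseteq I\smallsetminus\{a\}$, whose composites with the forgetful maps to $E(S)$ are weak equivalences;*
* *$\pi_jF(T)=0$ whenever $1\le j<|T|/\ell$.*

*Then the total complex of $E|_T$ has no homology in degrees $<|T|+|T|/\ell$.*

**Example 2.2.** If $E(S)=Z^S$ for a based path-connected space $Z$, then $F(T)$ is contractible for $|T|\ge2$ and we may take $\ell=1$. This recovers the degree bound for the homology of products that is used in [PT, §2]. In general, $F(T)$ measures the interactions that involve all members of $T$ at once.

The proof uses the higher dual Blakers–Massey theorem. Recall that a cube is *$k$-cartesian* if the map from its initial vertex to the homotopy limit of the other vertices is $k$-connected. It is *$k$-cocartesian* if the map to its terminal vertex from the homotopy colimit of the other vertices is $k$-connected. In the latter case, its total complex has no homology in degrees $\le k$.

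**Theorem 2.3** ([Go, Theorem 2.6]). *Suppose that $E|_S$ is $k(S)$-cartesian for every non-empty $S\subseteq T$, where $k(S)\le k(S')$ for $S\subseteq S'$. Then $E|_T$ is $k$-cocartesian, where $k$ is the minimum of $|T|-1+\sum_\alpha k(T_\alpha)$ over all partitions $\{T_\alpha\}$ of $T$ into non-empty sets.*

*Proof of Proposition 2.1.* We first show that each $F(T)$ is path-connected. For disjoint $A,C\subseteq I$, let $F(A;C)$ be the total homotopy fibre of the cube $S\mapsto E(S\cup C)$, for $S\subseteq A$. Then $F(\varnothing;C)=E(C)$, and for $a\notin A\cup C$ there is a fibre sequence
$$F(A\cup\{a\};C)\longrightarrow F(A;C\cup\{a\})\longrightarrow F(A;C).$$
By the first hypothesis, the right-hand map is surjective on $\pi_1$. Induction on $|A|$ shows that every $F(A;C)$ is path-connected, and in particular so is $F(T)=F(T;\varnothing)$.

Next, for a non-empty family $\mathcal K$ of subsets of $I$ that is closed under taking subsets, put $E(\mathcal K)=\operatorname{holim}_{S\in\mathcal K}E(S)$. Let $T\neq\varnothing$ be maximal in $\mathcal K$, and let $\partial T$ be its family of proper subsets. The map $E(\mathcal K)\to E(\mathcal K\smallsetminus\{T\})$ is a homotopy pullback of $E(T)\to E(\partial T)$, whose homotopy fibre is $F(T)$. By induction on the size of $\mathcal K$, every $E(\mathcal K)$ is path-connected.

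Thus $E(T)\to E(\partial T)$ has path-connected target, and its homotopy fibre is $(\lceil |T|/\ell\rceil-1)$-connected. So $E|_T$ is $\lceil|T|/\ell\rceil$-cartesian for every non-empty $T$. By Theorem 2.3, it is $(|T|-1+\lceil|T|/\ell\rceil)$-cocartesian. ∎

For links, the second hypothesis is supplied by multiple disjunction.

**Theorem 2.4** ([GK, Theorems A and B]). *Let $V$ be the interior of a compact $d$-manifold. Let $Q_1,\dots,Q_t\subset V$, with $t\geq 2$, be disjoint compact submanifolds built from handles of index at most $m\le d-3$. Then the cube of restriction maps $S\mapsto\operatorname{Emb}(\bigsqcup_{a\in S}Q_a,V)$ is $(3-d+t(d-m-2))$-cartesian.*

Now let $V$ be the interior of any compact connected $d$-manifold with non-empty boundary, and let $I$ be a finite set of intact sites in $V$. Let $Q$ be a non-empty closed submanifold of dimension $m\le d-3$ in the interior of $D_1\times[1,2]$, and place a translate of $Q$ in each site of $I$. For $S\subseteq I$, let $E(S)$ be the path component of the resulting split link in either

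* (a) the space of framed embeddings $S\times Q\to V$, when $Q$ is framed; or
* (b) the space $\operatorname{Emb}(S\times Q,V)/\mathrm{Diff}(Q)^S$ of $S$-indexed families of disjoint submanifolds.

**Lemma 2.5.** *In both cases, $E$ satisfies the hypotheses of Proposition 2.1 with $\ell=\lfloor(d-2)/(d-m-2)\rfloor$.*

*Proof.* For the first hypothesis, push a link off the site $B_a$ by a self-embedding of $V$ that is isotopic to the identity and fixes the other sites. Then adjoin the standard copy of $Q$ in $B_a$.

The second hypothesis is vacuous if $t=|T|\le\ell$, so suppose that $t\ge\ell+1\ge2$. Put $\kappa(t)=3-d+t(d-m-2)$. Since $(\ell+1)(d-m-2)\ge d-1$, we have $\kappa(\ell+1)\ge2\ge(\ell+1)/\ell$. As $\kappa$ has slope at least $1$, it follows that $\kappa(t)\ge t/\ell$.

The space $\Omega F(T)$ is the total homotopy fibre of the looped cube, so it does not change if we replace the components $E(S)$ by the full spaces. In case (a), Theorem 2.4 applied to $Q\times D^{d-m}$ therefore gives $\pi_jF(T)=0$ for $1\le j<\kappa(t)$. In case (b), the full spaces fibre over $B\mathrm{Diff}(Q)^S$ with fibre $\operatorname{Emb}(S\times Q,V)$. The cube of base spaces has contractible total homotopy fibre because $t\ge2$, so Theorem 2.4 applied to $Q$ gives the same conclusion. ∎

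Returning to the setting of §1.2, we obtain the estimate that will be used in §3.

**Corollary 2.6.** *For any word $w$, we have $H_i\langle\mathsf L^tw\rangle=0$ whenever $t>si$.*

*Proof.* Taking cones preserves this property, so we may assume that $w$ consists of states. Let $V$ be the manifold $\mathsf B^tw$, and let $T$ be the set of the first $t$ sites. Apply Lemma 2.5(a) to the unknots $K_a$. Here $m=q-1$, so $\ell=s$.

The standard unlink can be isotoped off any compact subset of $V$, so $G(V)$ preserves each component $E(S)$. By (M2), the cube of inclusions $\mathsf U\to\mathsf B$ at the sites of $T$ is equivalent to $S\mapsto E(S)/\!\!/G(V)$. By Proposition 2.1 and the Serre spectral sequence over $BG(V)$, its total complex has no homology in degrees $<t+t/s$. By Lemma 1.3(3), this homology is that of $\langle\mathsf L^tw\rangle$ shifted up by $t$. ∎

The following consequence is not needed later. It is the direct analogue for links of the argument of [PT, §2]. In case (b), let $C_n(V;Q)=E(\{1,\dots,n\})/\Sigma_n$ be the moduli space of split links made of $n$ copies of $Q$. Palmer [Pa] proved homology stability for moduli spaces of disconnected submanifolds when $2m+3\le d$. For submanifolds contained in a ball, we need only $m+3\le d$.

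**Corollary 2.7.** *The map $C_n(V;Q)\to C_{n+1}(V;Q)$ that adjoins a copy of $Q$ near the boundary induces an isomorphism on homology in degrees $\le n/\max(2,\ell)-1$.*

*Proof.* Forgetting, relabelling and adjoining components make $S\mapsto H_jE(S)$ a functor on finite sets and partially defined injections. By [CEF, Theorem 4.1.5], it decomposes as $H_jE(S)=\bigoplus_{T\subseteq S}N_j(T)$, with the forgetful maps acting as projections. So $N_j(T)$ is the homology of the total complex of $E|_T$ in degree $j+|T|$, and it vanishes for $|T|>\ell j$.

By Shapiro's lemma, the Serre spectral sequence of $C_n(V;Q)\to B\Sigma_n$ has
$$E^2_{k,j}=\bigoplus_{t\le \min(n,\ell j)}H_k\bigl(\Sigma_t\times\Sigma_{n-t};N_j(\{1,\dots,t\})\bigr),$$
where $\Sigma_{n-t}$ acts trivially on the coefficients. By Nakaoka's theorem [N], $H_k(\Sigma_r)\to H_k(\Sigma_{r+1})$ is an isomorphism for $2k\le r$, with any constant coefficients. So the map of $E^2$ pages is an isomorphism for $2k+\ell j\le n$, and comparison of spectral sequences finishes the proof. ∎

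## 3. Homology stability for moduli spaces of manifolds

By (2), Theorem A is the case $t=0$ of the following statement, in which linked components count towards the genus.

**Theorem 3.1.** *We have $H_i\langle\mathsf P^h\mathsf L^t\mathsf R\rangle=0$ whenever $h+t\ge(s+2)i+4$.*

We construct a resolution in §3.1 and use it to prove Theorem 3.1 in §3.2. Theorem B is proved in §3.3.

### 3.1. Systems of $p$-spheres

Let $V$ be an oriented simply connected $d$-manifold without boundary. A *summand* of $V$ is an embedded copy of $S^p\times S^q$ minus an open disc, containing the spheres $x=S^p\times\{*\}$ and $y=\{*\}\times S^q$. Intersection with $y$ defines its *functional* $\varphi\colon\pi_p(V)\to\mathbb Z$, with sign chosen so that $\varphi(x)=1$.

Let $\Lambda(V)\subseteq\operatorname{Hom}(\pi_p(V),\mathbb Z)$ be the span of the functionals of all summands. Let $A(V)$ be the kernel of the homomorphism $\pi_p(V)\to\pi_p(BO)$ given by the tangent bundle. Since $p<q$, the elements of $A(V)$ are exactly the classes of framed embedded spheres.

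**Definition 3.2.** A *unimodular system* in $V$ is a finite sequence of disjoint framed embeddings $z_j\colon S^p\to V$, with framings compatible with the orientations, for which there exist $\psi_j\in\Lambda(V)$ with $\psi_j(z_{j'})=\delta_{jj'}$. Let $X_k(V)$ be the space of unimodular systems $(z_0,\dots,z_k)$ together with real labels $r_0<\dots<r_k$. Forgetting spheres makes $X_\bullet(V)$ a semi-simplicial space. It is functorial for orientation-preserving open embeddings.

**Proposition 3.3.** *Suppose that $V$ contains $h$ disjoint summands.*

1. *The group $G(V)$ acts transitively on unimodular systems of length $k$, for each $k\le h-2$.*
2. *The realisation $|X_\bullet(V)|$ is $\lfloor(h-3)/2\rfloor$-connected.*

We need two lemmas. The first adapts a construction of Wall [W].

**Lemma 3.4.** *Let $\varphi$ be the functional of a summand, and let $v\in A(V)$ satisfy $\varphi(v)=0$. Then some element of $G(V)$ acts on $\pi_p(V)$ by $z\mapsto z+\varphi(z)v$.*

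*Proof.* The summand exhibits $V$ as the result of surgery on a manifold $V'$ along the $(p-1)$-sphere $C=\Delta(\partial(\frac12D^p)\times0)$, for some embedding $\Delta\colon D^p\times D^q\to V'$. We have
$$\pi_p(V)=\ker\varphi\oplus\mathbb Zx,\qquad \ker\varphi=\pi_p(V'\smallsetminus C)\cong\pi_p(V'),$$
where the last isomorphism holds because $C$ has codimension $q+1\ge p+2$.

Represent $v$ by a framed sphere disjoint from the image of $\Delta$, and form its connected sum with the core disc of $\Delta$ near the centre. After thinning $\Delta$ if necessary, this gives a second embedding $\Delta'\colon D^p\times D^q\to V'$, which agrees with $\Delta$ outside $\frac14D^p\times D^q$. By the disc theorem there is $f\in G(V')$, isotopic to the identity, with $f\circ\Delta=\Delta'$. It is the identity near $C$, so it induces a diffeomorphism of $V$. This diffeomorphism fixes $\ker\varphi$ and sends $x$ to $x+v$. ∎

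Call a simplicial complex *$r$-conic* if, for every set of at most $r$ vertices, there is a vertex $u$ such that $\tau\cup\{u\}$ is a simplex for every simplex $\tau$ on that set, including the empty one. The second lemma is due to Kahle [Ka] for flag complexes and to Barmak and Farber in general (see [F]). We include the short proof.

**Lemma 3.5.** *For $r\geq 0$, an $r$-conic complex is $(\lfloor r/2\rfloor-1)$-connected.*

*Proof.* We use induction on $r$. A $0$-conic complex is non-empty, so we may assume that $r=2k+2$ with $k\ge0$. Cover the complex by the closed stars of its vertices, which are contractible.

For $t\le r$, the intersection of the stars of $v_1,\dots,v_t$ is $(r-t)$-conic, as one sees by adding $v_1,\dots,v_t$ to the given set of vertices. If $t\ge2$, it is therefore $(k-\lceil t/2\rceil)$-connected, and in particular $(k-t+1)$-connected. By the nerve theorem [Bj, Theorem 10.6], the complex is $k$-connected if the nerve of the cover is. Any $r$ stars intersect, so the nerve is $2k$-connected. ∎

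*Proof of Proposition 3.3.* Let $x_1,\dots,x_h$ be the framed $p$-spheres of the given summands. Let $e_1,\dots,e_h$ be their classes and $\varepsilon_1,\dots,\varepsilon_h$ the functionals of the summands.

(1) Let $(z_1,\dots,z_k)$ be a unimodular system. We first arrange that its classes are $(e_1,\dots,e_k)$. By induction on $k$, we may assume that they are $(e_1,\dots,e_{k-1},z)$. Among all systems of this form in the given orbit, choose one for which the ideal
$$(c)=(\varepsilon_k(z),\dots,\varepsilon_h(z))\subseteq\mathbb Z$$
is maximal under inclusion. Let $L$ be the span of $e_k,\dots,e_h$, which has rank at least $3$. Write $\sum_{j\ge k}\varepsilon_j(z)e_j=cu$, where $L=\mathbb Zu\oplus L'$.

Let $\varphi$ be the functional of any summand, and put $\varphi'=\varphi-\sum_{j<k}\varphi(e_j)\varepsilon_j$. Since $L'$ has rank at least $2$, it contains a primitive vector $v$ with $\varphi(v)=0$. Also $\varepsilon_j(v)=0$ for $j<k$. By Lemma 3.4, the automorphism $\mathrm{id}+\varphi'(-)v$ is therefore induced by an element of $G(V)$. It fixes $e_1,\dots,e_{k-1}$ and replaces $cu$ by $cu+\varphi'(z)v$. By maximality, $c$ divides $\varphi'(z)$.

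By linearity, $c$ divides $\psi(z)$ for every $\psi\in\Lambda(V)$ that vanishes on $e_1,\dots,e_{k-1}$. Unimodularity now gives $c=\pm1$. The elementary automorphisms of $L$ are realised by Lemma 3.4, so we may assume that $cu=e_k$. One more application of that lemma, with $\varphi=\varepsilon_k$ and $v=e_k-z$, sends $z$ to $e_k$ and fixes $e_1,\dots,e_{k-1}$.

Next we isotope the underlying embeddings to $x_1,\dots,x_k$, one at a time. Suppose that $z_1,\dots,z_{j-1}$ are already standard, and let $V_j$ be their complement. It is simply connected since $q\ge3$. The map $\pi_p(V_j)\to\pi_p(V)$ is injective. For $q\ge p+2$ this is general position. For $q=p+1$, the group $\pi_{p+1}(V,V_j)$ is generated by normal discs, and these are the images of the $q$-spheres of the summands, so the boundary map to $\pi_p(V_j)$ is zero.

Hence $z_j$ and $x_j$ are homotopic in $V_j$. Homotopic embeddings of $S^p$, with $p\geq 2$, in a simply connected manifold of dimension at least $2p+1$ are isotopic [Hae]. By isotopy extension we may assume that $z_j=x_j$ as embeddings.

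Finally, the two framings of $x_j$ differ up to homotopy by a map $\alpha\colon S^p\to SO(q)\subset SO(q+1)$, which we may take to be the identity on an open set. The diffeomorphism $(\xi,\eta)\mapsto(\xi,\alpha(\xi)\eta)$ of $S^p\times S^q$ is the identity on a disc. It therefore gives a diffeomorphism supported in the $j$th summand that realises this change of framing.

(2) Let $X^\delta_\bullet$ be $X_\bullet(V)$ with the discrete topology. Since vertices are ordered by their labels, we may regard it as a simplicial complex.

Given at most $h-1$ vertices, there is a primitive integral combination $\varepsilon$ of $\varepsilon_1,\dots,\varepsilon_h$ that vanishes on their classes. Choose $e$ in the span of $e_1,\dots,e_h$ with $\varepsilon(e)=1$. Since $2p<d$, we can represent $e$ by a framed sphere disjoint from the given ones, and we give it a label larger than theirs. This new vertex may be adjoined to any simplex on the given vertices: if that simplex has dual functionals $\psi_j$, then the enlarged one has dual functionals $\psi_j-\psi_j(e)\varepsilon$ and $\varepsilon$.

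So $X^\delta_\bullet$ is $(h-1)$-conic, and by Lemma 3.5 it is $n$-connected for $n=\lfloor(h-3)/2\rfloor$. The same argument shows that, for a $k$-simplex $\sigma$ with $k\le h-2$, the part of its link with labels greater than those of $\sigma$ is $(h-k-2)$-conic.

We restore the topology as in [GRW, proof of Theorem 5.6]. Let $Y_{k,l}\subseteq X_k(V)\times X_l^\delta$ be the open subset of pairs whose concatenation lies in $X_{k+l+1}(V)$. The fibres of $|Y_{k,\bullet}|\to X_k(V)$ are the partial links just considered. This map is a Serre microfibration, and a Serre microfibration with $(r-1)$-connected fibres is $r$-connected [GRW, Propositions 2.8 and 2.6]. So it is $\lfloor(h-k-2)/2\rfloor$-connected, and in particular $(n-k)$-connected.

It follows that $|Y_{\bullet,\bullet}|\to|X_\bullet(V)|$ is $n$-connected. Linear interpolation in the concatenated simplices is a homotopy from this map to one that factors through the $n$-connected space $|X_\bullet^\delta|$. Hence $|X_\bullet(V)|$ is $n$-connected. ∎

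### 3.2. Trading handles for links

**Lemma 3.6.** *Suppose that $h\ge2i+3$, and that $H_{i-k}\langle\mathsf P^{h-k-1}\mathsf L^{t'}\mathsf R\rangle=0$ for all $1\le k\le i$ and all $t'\ge t$. Then the inclusion $\mathsf U\subset\mathsf P$ induces a surjection*
$$H_i\langle\mathsf U\mathsf P^{h-1}\mathsf L^t\mathsf R\rangle\longrightarrow H_i\langle\mathsf P^h\mathsf L^t\mathsf R\rangle .$$

*Proof.* The complex $\langle\mathsf P^h\mathsf L^t\mathsf R\rangle$ comes from a $(t+1)$-cube of simply connected manifolds $V$ and open inclusions. All of them contain the same $h$ summands, with belt spheres $x_1,\dots,x_h$. Apply to this cube the augmented semi-simplicial space
$$X_\bullet(V)/\!\!/G(V)\longrightarrow BG(V),$$
and take total complexes in the cube directions. By Proposition 3.3(2), the realised augmentation is $(i+1)$-connected at each vertex of the cube. So it induces a surjection on $H_i$ of the total complexes.

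For $k\le i$ we have $k+1\le h-2$, and the space of labels is contractible. By Proposition 3.3(1) and (M2), the map
$$BG\bigl(V\smallsetminus(x_1\cup\dots\cup x_{k+1})\bigr)\longrightarrow X_k(V)/\!\!/G(V)$$
determined by the standard simplex is a weak equivalence. It is natural in the cube. The spectral sequence of the skeletal filtration therefore has
$$E^1_{k,j}=H_j\langle\mathsf U^{k+1}\mathsf P^{h-k-1}\mathsf L^t\mathsf R\rangle\qquad\text{for }k\le i.$$
By Lemma 1.3, this is a direct sum of groups $H_j\langle\mathsf P^{h-k-1}\mathsf L^{t'}\mathsf R\rangle$ with $t'\ge t$. Thus $E^1_{k,i-k}=0$ for $k\ge1$, and $E^1_{0,i}$ surjects onto the abutment in degree $i$. Composing with the augmentation gives the map in the statement. ∎

*Proof of Theorem 3.1.* We use induction on $i$ and, for fixed $i$, descending induction on $t$. There is nothing to prove for $i<0$, and Corollary 2.6 covers all $t>si$. So let $t\le si$ and $h+t\ge(s+2)i+4$. Then $h\ge2i+4$.

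Lemma 3.6 applies to both $h$ and $h-1$. Indeed, for $k\ge1$ and $t'\ge t$ we have
$$(h-k-2)+t'\ \ge\ (s+2)i+2-k\ \ge\ (s+2)(i-k)+4,$$
so its vanishing hypothesis holds by induction on $i$.

Single out two of the sites in state $\mathsf P$, say $a$ and $b$, and put $w=\mathsf P^{h-2}\mathsf L^t\mathsf R$. The descending induction on $t$ gives
$$H_i\langle\mathsf L_a\mathsf P_bw\rangle=0=H_i\langle\mathsf P_a\mathsf L_bw\rangle.\tag{3}$$
Consider the maps
$$H_i\langle\mathsf O_a\mathsf U_bw\rangle\longrightarrow H_i\langle\mathsf O_a\mathsf P_bw\rangle\longrightarrow H_i\langle\mathsf U_a\mathsf P_bw\rangle\longrightarrow H_i\langle\mathsf P_a\mathsf P_bw\rangle .$$
The first and third are surjective by Lemma 3.6, and the second is surjective by (3).

By Lemma 1.3(2), the source of this composite is
$$H_i\langle\mathsf O_a\mathsf O_bw\rangle\oplus H_i\langle\mathsf O_a\mathsf L_bw\rangle.$$
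The composite vanishes on the first summand by Lemma 1.4. It also factors through $H_i\langle\mathsf P_a\mathsf U_bw\rangle$, because inclusions at different sites commute. By naturality of the splitting, the second summand maps there into $H_i\langle\mathsf P_a\mathsf L_bw\rangle$, which is zero by (3).

The composite is thus both surjective and zero, so $H_i\langle\mathsf P^h\mathsf L^t\mathsf R\rangle=0$. This proves Theorem 3.1, and with it Theorem A. ∎

### 3.3. Instability for $S^1\times S^{d-1}$

When $p=1$, the unknots $K_a$ have codimension two and the estimate of §2 is not available. We detect the failure of stability with the barbell diffeomorphisms of Budney and Gabai [BG], whose construction we recall in the proof.

*Proof of Theorem B.* Let
$$W=(S^2\times D^{d-2})\,\natural\,(S^{d-2}\times D^2).$$
It is simply connected and has connected boundary. Let $D=\{*\}\times D^{d-2}$ be a properly embedded disc in the first summand, and let $S=S^{d-2}\times\{0\}$ be the core of the second.

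We first construct $\beta\in\mathrm{Diff}_\partial(W)$ such that the cycle $\beta(D)-D$ is homologous to $S$. View $W$ as the complement in $W^+=S^{d-2}\times D^2$ of a thin neighbourhood of an unknotted, properly embedded $(d-3)$-disc $C$. Together with a disc in $\partial W^+$, the disc $C$ bounds a half-disc $\Delta$ with $\Delta\cap W=D$. The half-discs $\Delta$ and $\Delta\#S$ have thickenings that agree near their boundaries. Shrinking both thickenings towards $\partial W^+$ and using isotopy extension, we find an element of $\mathrm{Diff}_\partial(W^+)$ that carries the first parametrised thickening to the second. It is the identity near $C$, so it restricts to the required $\beta$.

Now form $W_g$ by taking the connected sums away from $D$ and the two core spheres, and choose a basepoint in the boundary. The group $\Pi_g=\pi_1(W_g)$ is free of rank $g$, and $W_g\simeq W\vee\bigvee^g(S^1\vee S^{d-1})$. So the universal cover satisfies
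$$H_{d-2}(\widetilde W_g)\cong\mathbb Z[\Pi_g]\otimes H_{d-2}(W).$$
This module has a basis consisting of $S$ and, if $d=4$, the other core sphere. The basis elements are represented by spheres in the preferred lift of the boundary.

For $f\in\mathrm{Diff}_\partial(W_g)$, let $\tilde f$ be the lift that fixes this copy of the boundary, and let $\widetilde D$ be the lift of $D$ that meets it. Define $\theta(f)\in\mathbb Z[\Pi_g]$ to be the coefficient of $S$ in the cycle $\tilde f(\widetilde D)-\widetilde D$. The map $\tilde f$ is $f_*$-equivariant and fixes the basis, so
$$\theta(ff')=\theta(f)+f_*\theta(f').$$
Hence $\theta$ induces a homomorphism
$$\bar\theta\colon H_1(\mathcal M(W_g))\longrightarrow\mathbb Z[\Pi_g/\mathrm{Aut}(\Pi_g)]$$
to the free abelian group on the set of automorphism orbits.

This homomorphism is surjective. Given $\gamma\in\Pi_g$, join thin neighbourhoods of the two core spheres along an arc that represents $\gamma$ and misses $D$. The result is an embedded copy of $W$ in $W_g$ that meets $D$ in its own copy of that disc. Implanting $\beta$ there gives a diffeomorphism with $\theta=\pm\gamma$.

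A diffeomorphism of $W_{g+1}$ that comes from $W_g$ has $\theta\in\mathbb Z[\Pi_g]$. It therefore remains to find infinitely many automorphism orbits in $\Pi_{g+1}$ that miss $\Pi_g$. Let $\gamma_1,\dots,\gamma_{g+1}$ be free generators, and for odd $n>0$ put
$$\omega_n=\gamma_1^{2n}\cdots\gamma_{g+1}^{2n}.$$
These lie in distinct orbits, since their images in the abelianisation have different divisibilities.

Let $J\subset\mathbb F_2[\Pi_{g+1}]$ be the augmentation ideal. Then $\omega_n-1\in J^2$, and its class in $J^2/J^3\cong H_1(\Pi_{g+1};\mathbb F_2)^{\otimes2}$ is $\sum_j\gamma_j\otimes\gamma_j$, a tensor of rank $g+1$. This rank is invariant under automorphisms. For an element $\omega\in\Pi_g$ with $\omega-1\in J^2$, it is at most $g$. So the orbit of $\omega_n$ misses $\Pi_g$, and the cokernel of the stabilisation map on $H_1$ has infinite rank. ∎
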